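\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[textwidth=14cm,centering]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Xc}{\check{X}}
\newcommand{\Lc}{\check{L}}
\newcommand{\subs}{\subseteq}
\newcommand{\minus}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title[Existential closedness for products of balls]{Existential closedness holds for Hilbert modular varieties and ball quotients}
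\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the existential closedness conjecture for every simple Shimura variety which is uniformized by a product of complex balls. This includes all Hilbert modular varieties and all arithmetic ball quotients.
\end{abstract}

\maketitle

Zilber conjectured that a system of exponential polynomial equations has a complex solution unless its dimensions, or the functional equation of $\exp$, prevent it \cite{Zilber}. Aslanyan and Kirby made the corresponding conjecture for the $j$-function \cite{AK}, and Eterovi\'c and Zhao took up the problem for the uniformization $q\colon X\to S$ of a Shimura variety \cite{EZ}. Statements of this kind are called \emph{existential closedness}.

For the $j$-function, see Eterovi\'c and Herrero \cite{EH}, Gallinaro \cite{Gallinaro}, who brought Ratner's theorem into the subject, and the recent preprint of Aslanyan \cite{Aslanyan}. For simple Shimura varieties of higher dimension, the closest earlier work is \cite{EZ}. It treats subvarieties of $X\times S$ which project dominantly to $X$, and certain products $L\times W$ with $L$ totally geodesic. As far as I know, the conjecture has not been proved for any simple Shimura variety of dimension greater than one.

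Let $\bG$ be a $\Q$-simple adjoint group all of whose non-compact real factors are $\PU(m,1)$. Its symmetric space $X=X_1\times\dots\times X_r$ is a product of $r\ge1$ unit balls in $\C^m$. It has dimension $n=mr$ and is open in $\Xc=(\PP^m)^r$. Let $\Gamma$ be an arithmetic subgroup of $G=\bG(\R)^+$, let $S=\Gamma\backslash X$, and let $E\subs X\times S$ be the graph of the quotient map $q$. Examples are Hilbert modular varieties, quaternionic Shimura varieties, Picard modular varieties and compact arithmetic ball quotients.

\begin{theorem}\label{main}
Let $V\subs\Xc\times S$ be an irreducible algebraic subvariety of dimension at least $n$ which meets $X\times S$. Suppose that neither projection of $V\cap(X\times S)$ is contained in a proper weakly special subvariety. Then $V\cap E$ is Zariski dense in $V$.
\end{theorem}

Simplicity is needed, since the usual formulation for products fails for an elementary reason. In $\HH^3\times\C^3$, the equations $z_2=z_1+2i$ and $z_3=i(1+y_2)/(1-y_2)$ leave $y_1,y_2,y_3$ free and impose no special relation on $z_1,z_2,z_3$. They have no solution with $y_k=j(z_k)$, because $\im z_2>2$ gives $|y_2|>1$ and so $z_3\notin\HH$. Simple groups with real factors of higher rank, as for $\mathcal A_g$ with $g\ge2$, are not covered by the proof given here.

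The first step of the proof loosely resembles the argument by which Kirby showed that $\Q$ is not universally definable in $(\C,\mathbb{Z})$ and in pseudo-exponentiation \cite{Kirby}. He works at a \emph{generic real} point, where all the algebraic branches in question are analytic, so that avoiding a discrete set passes to rational points nearby and then to a limit. We work at a generic point of the real boundary of $X$, and approximation by $\Gamma$ replaces approximation by rationals. From a counterexample we obtain a chain of simpler counterexamples, ending in a product $L\times W$ with $L$ totally geodesic.

At that point a further argument is required, because $q(L)$ can be Zariski dense without being dense (compare \cite{UY}). For instance, in a Hilbert modular fourfold containing a Hilbert modular surface $\{(z,z,w,w)\}$, the disc $\{(z,z,c,c')\}$ stays near that surface when $c'$ is near $c$. In such cases we show that a circle of translates of $L$ avoids $W$, and then that a whole annulus of translates does. This gives a larger counterexample. Section~1 describes varieties near the boundary, section~2 collects what we need about Shimura varieties and dynamics, and section~3 proves Theorem~\ref{main}.

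\section{Algebraic varieties near the boundary}

For $J\subs\{1,\dots,r\}$ write $X_J$, $\Xc_J$ and $G_J$ for the products of the factors indexed by $J$. Besides the ball coordinates, we use affine coordinates $(w,v)\in\C\times\C^{m-1}$ on $\PP^m$ in which the ball is $\im w>|v|^2$. Let $o$ be their origin, a boundary point, and put $a_t(w,v)=(e^{-2t}w,e^{-t}v)$. Once $J$ is given, $o$ also denotes $(o)_{j\in J}$ and $a_t$ denotes the diagonal element of $G_J$.

A \emph{diagonal ball} in $X_J$ is a $G_J$-translate of $\Delta=X_J\cap\delta(\C^d)$, where $1\le d\le m$ and
\[\delta(w,v)=\big((w,v,0)\big)_{j\in J},\qquad (w,v)\in\C\times\C^{d-1}.\]
The next proposition is an instance of the scaling method of several complex variables.

\begin{prop}\label{scaling}
Let $Y$ be a smooth irreducible variety and $x\colon Y\to\Xc_K$ a non-constant morphism whose image meets $X_K$. There are a non-empty $J\subs K$ and a real-analytic hypersurface $M\subs Y$ with the following properties.
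\begin{enumerate}[(i)]
\item On $M$ we have $x_j\in\partial X_j$ for $j\in J$, and $x_i\in X_i$ for $i\in K\minus J$.
\item Along $M$, the map $x_J$ is a submersion to the smooth locus $D$ of the Zariski closure of its image, and $d=\dim D\ge1$.
\item Through each point of $M$ there is an analytic arc $p(s)$ in $M$, and there is an analytic arc $\phi(s)$ in $G_J$, such that $\phi(s)o=x_J(p(s))$ is non-constant in every factor. Moreover $D$ has charts $\eta_s$ centred at $\phi(s)o$, analytic in $s$, with
\[a_{-t}\,\phi(s)^{-1}\,\eta_s(e^{-2t}w,e^{-t}v)\longrightarrow\delta(w,v)\qquad(t\to\infty)\]
locally uniformly in $(s,w,v)$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\Omega=x^{-1}(X_K)$ is open, semialgebraic and non-empty. It is not dense, since a closed ball contains no projective curve. As $Y$ is connected, the boundary of $\Omega$ contains an analytic hypersurface $M$ with $\Omega$ on one side. Proper complex subvarieties meet $M$ in nowhere dense sets, so after shrinking $M$ we have (i) and (ii).

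For $j\in J$, the function $\rho_j=|x_j|^2-1$, in ball coordinates, is plurisubharmonic, negative on $\Omega$ and zero on $M$. By the Hopf lemma it is a defining function for $M$. Its Levi form is $|dx_j|^2$, so the Levi null space of $M$ is $\ker dx_j$. This space is therefore independent of $j$, and equals $\ker dx_J$. Hence, near $x_J(M)$, every projection $D\to\PP^m$ is an immersion, and the $\rho_j$ define one and the same hypersurface of $D$, with the same negative side.

Let $\xi\in x_J(M)$. Take $\phi\in G_J$ with $\phi o=\xi$, and let $(w_j,v_j)$ be the coordinates of $\phi^{-1}$, restricted to $D$. The functions $r_j=\im w_j-|v_j|^2$ are also defining functions, so the forms $dw_j$ at $\xi$ are positive multiples of each other. We make them equal by composing $\phi$ with dilations. Then $r_j/r_{j'}$ has value $1$ at $\xi$, so the positive definite forms $|dv_j|^2$ agree on the common kernel of the $dw_j$. After composing $\phi$ with unitary maps of the $v_j$, we obtain coordinates $(w,v)$ on $D$, with $w$ one of the $w_j$, in which
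\[w_j=w+Q_j(v)+O(|w|^2+|w||v|+|v|^3),\qquad v_j=(v,0)+O(|w|+|v|^2).\]
Here $Q_j$ is a holomorphic quadratic form. Give $w$ weight $2$ and $v$ weight $1$. The weight $2$ parts of the $r_j$ agree, so $\im Q_j=0$ and thus $Q_j=0$. This gives the limit in (iii).

Finally, take any analytic arc in $M$ along which $x_J$ is an immersion. On a short piece of it all the above choices can be made analytically, and the error terms are then uniform.
\end{proof}

\section{Shimura varieties}

Theorem~\ref{main} follows from the same statement for a subgroup of finite index, so we assume that $\Gamma$ is neat. The group $G$ acts on $\Xc\times S$ through the first factor, and $\Gamma$ preserves $E$.

Since $\bG$ is $\Q$-simple, a proper rational parabolic subgroup is proper in every real factor, and so fixes a boundary point of every $X_i$. In particular the Baily--Borel compactification $\bar S\subs\PP^N$ adds only finitely many points to $S$.

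The \emph{weakly special} subvarieties of $X$ are the complete totally geodesic complex submanifolds with algebraic image, including points \cite{Moonen}. Those of $S$ are their images. Each is a fibre $X'\times\{x''\}$ of a \emph{special} subvariety $X'\times X''$, split over $\Q$, and there are only countably many special subvarieties. We call a point of $X$ or $S$ \emph{generic} if it lies in no proper special subvariety. By simplicity of $\bG$, a proper weakly special subvariety of positive dimension contains no generic point. For a totally geodesic complex submanifold $L$ we write $\Lc$ for its Zariski closure, and we have $\Lc\cap X=L$.

\begin{theorem}[Ax--Schanuel, \cite{MPT}]\label{AS}
If $V\subs\Xc\times S$ is algebraic of dimension $n$, then every positive-dimensional irreducible component of $V\cap E$ projects into a proper weakly special subvariety of $S$.
\end{theorem}

Uniform consequences such as the following are well known; compare \cite{DR}.

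\begin{lemma}\label{persist}
Let $V\subs\Xc\times S$ be closed and irreducible of dimension $n$. There is a closed analytic set $S_V\subs S$, containing no generic point, with the following property. Let $g\in G$ and let $(x,y)\in gV\cap E$ with $y\notin S_V$. Then $(x,y)$ is isolated in $gV\cap E$. If it is also a smooth point of $gV$, and $\psi_i$ are holomorphic maps from a neighbourhood of it in $gV$ to $X\times S$ which converge uniformly to the inclusion, then the image of $\psi_i$ meets $E$ for large $i$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closure of the $\bG(\C)$-orbit of $\bar V$ in the Chow variety of $\Xc\times\bar S$. Let $A\subs\mathcal C\times X$ be the analytic set of pairs $(V',x)$ with $(x,q(x))\in V'$. The points at which the fibre of $A\to\mathcal C$ has positive local dimension form a closed analytic subset. Since $\mathcal C$ is compact, its projection to $X$ is closed and analytic. The projection is $\Gamma$-invariant, and by Theorem~\ref{AS} it contains no generic point. Let $S_V$ be its image. The last assertion holds because $E$ is locally defined by $n$ equations, and an isolated zero of a holomorphic map from $\C^n$ to $\C^n$ survives small perturbations.
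\end{proof}

We use some standard facts about $\PU(m,1)$; see \cite{CG}. A connected non-compact simple subgroup has exactly one totally geodesic orbit in the ball. This orbit is a real or complex hyperbolic subspace, and it lies in every invariant totally geodesic subspace. The centralizer of the subgroup fixes the orbit pointwise. In particular, two commuting non-compact simple subgroups of $G$ cannot both act non-trivially on the same $X_i$.

\begin{theorem}[Ratner \cite{Ratner}; see also Shah \cite{Shah}]\label{Ratner}
Let $U\subs G$ be generated by unipotent one-parameter subgroups, let $\bH$ be the smallest $\Q$-subgroup of $\bG$ containing $U$, and let $H=\bH(\R)^+$. Then the closure of $\Gamma U$ is $\Gamma H$, and $\Gamma_H=\Gamma\cap H$ is a lattice in $H$.
\end{theorem}

Below, an \emph{algebraic} group means an open subgroup of the real points of a linear algebraic group.

\begin{theorem}[Yang \cite{Yang}]\label{Yang}
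Let $F$ be a connected algebraic group with a lattice $\Lambda$. Let $G'\subs F$ be a connected semisimple subgroup whose simple factors have real rank one, and suppose that $yG'$ is dense in $\Lambda\backslash F$. Let $a_t$ be a split algebraic one-parameter subgroup of $G'$, non-trivial in each simple factor, and let
\[P'=\{p\in G' : \lim_{t\to\infty}a_{-t}pa_t\text{ exists}\}.\]
Let $f$ be an analytic map from a compact interval to $G'$ which is non-constant in each factor of $G'/P'$. Then one of the following holds.
\begin{enumerate}[(a)]
\item The curves $s\mapsto yf(s)a_t$ equidistribute in $\Lambda\backslash F$ as $t\to\infty$.
\item There are $g\in G'$ and a proper algebraic subgroup $F'$ of $F$ containing the $a_t$, such that $ygF'$ is closed of finite volume and $f$ takes values in $g(F'\cap G')P'$.
\end{enumerate}
\end{theorem}

Yang's hypothesis is that the curve lies in no weakly unstable Schubert variety. In the case stated, such a variety is a point in some factor of $G'/P'$. We use his theorem to keep genericity when passing to a limit.

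\begin{lemma}\label{limit}
Let $\phi(s)$ be an analytic arc in $G_J$ with $\phi(s)o$ non-constant in every factor. There is a subinterval of values of $s$ for which the following holds. Let $x\in X$, and suppose that the point $\lim_{t\to\infty}\phi(s)a_tx$ of $\Xc$ is not in the Zariski closure of any proper special subvariety. Then there are $s_i\to s$, $t_i\to\infty$ and $\gamma_i\in\Gamma$ such that $\gamma_i\phi(s_i)a_{t_i}$ converges to some $g\in G$ with $gx$ generic.
\end{lemma}

\begin{proof}
Let $P$ be the stabilizer of $o$ in $G_J$. Choose $g_0\in G_J$ and a connected algebraic subgroup $F$ of $G$ containing the $a_t$, such that $\Gamma g_0F$ is closed of finite volume and, on some subinterval, $\phi$ takes values in $g_0F_JP$, where $F_J=(F\cap G_J)^0$. This is possible with $F=G$, and we take $\dim F$ to be minimal. Note that $F_J$ moves $o$ in every factor.

The group $F_J$ is normal in $F$, so it is unimodular. If its unipotent radical acts non-trivially on $X_j$, that radical fixes a unique boundary point, which is then fixed by $F_J$. It must be the fixed point of $a_t$ other than $o$. So $a_t$ contracts the whole Lie algebra of the radical, and by unimodularity the radical is trivial. The connected centre of $F_J$ is compact: otherwise its image in some factor would contain a loxodromic element fixing $o$, and $F_J$ would fix $o$ in that factor. Hence $F_J=G'K'$, where $G'$ is the product of the non-compact simple factors and contains the $a_t$, and $K'$ is compact and centralizes $G'$. In particular $K'\subs P$.

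On a smaller interval we can now write $\phi(s)=g_0f(s)b(s)$, with $f(s)\in G'$ and $b(s)\in P$ analytic. Each simple factor of $G'$ acts non-trivially on some $X_j$ on which the others act trivially. So it has rank one, and $a_t$ and $f$ satisfy the hypotheses of Theorem~\ref{Yang}. By Theorem~\ref{Ratner} and minimality, $\Gamma g_0G'$ is dense in $\Gamma g_0F$. Alternative (b) cannot hold on any subinterval, since after shrinking that subinterval and passing to identity components it would contradict minimality. So (a) holds on every subinterval.

Fix $s$, and let $z=\lim_{t\to\infty}a_{-t}b(s)a_t$. This convergence is locally uniform in $s$. By (a), every element of $g_0Fz$ is a limit of elements $\gamma_i\phi(s_i)a_{t_i}$ with $s_i\to s$ and $t_i\to\infty$. Suppose that no point of $g_0Fzx$ is generic. By the Baire category theorem and analyticity, $g_0Fzx$ lies in a single proper special subvariety $X'$. The points $g_0f(s)a_tzx$ of $X'$ have the same limit as $\phi(s)a_tx$, namely the point whose $J$-coordinates are $\phi(s)o$ and whose other coordinates are those of $x$. This contradicts the hypothesis.
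\end{proof}

To deal with the cusps we need one more result.

\begin{theorem}[Siu \cite{Siu}]\label{Siu}
Let $A$ be an irreducible closed analytic subset of dimension $p$ in an open set $\Omega\subs\C^N$, and let $\Omega'\subs\Omega$ be an open set which meets $A$. Every closed positive current of bidimension $(p,p)$ on $(\Omega\minus A)\cup\Omega'$ extends to a closed positive current on $\Omega$.
\end{theorem}

\section{The proof of Theorem~\ref{main}}

We will replace a counterexample by others several times. The next definition records what has to be preserved.

\begin{defn}
Let $V\subs\Xc\times S$ be a closed irreducible subvariety of dimension $n$, and let $Z$ be a proper closed analytic subset of $V$ which contains the singular locus. The pair $(V,Z)$ is \emph{barren} if
\begin{enumerate}
\item the projection of $V$ to $\Xc$ has dimension $k(V)\ge1$;
\item $V$ contains a point $(x,y)\in X\times S$ with $x$ and $y$ both generic; and
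\item $V\cap E\subs Z$.
\end{enumerate}
It is \emph{straight in} $I\subs\{1,\dots,r\}$ if $V=\Lc\times V'$ and $Z=\Lc\times Z'$, where $L\subs X_I$ is a product of diagonal balls over the blocks of a partition of $I$, and $V'\subs\Xc_{I^c}\times S$.
\end{defn}

Every barren pair is straight in the empty set.

\begin{lemma}\label{start}
If Theorem~\ref{main} fails, there is a barren pair.
\end{lemma}

\begin{proof}
Let $V_0$ be a counterexample, which we may take to be closed, and let $Z_0$ be the Zariski closure of $V_0\cap E$. Points are weakly special, so the projection $x$ is non-constant on $V_0$. Proper special subvarieties, on either side, cut out countably many proper subvarieties of $V_0$. Hence there is a smooth point $p\notin Z_0$ of $V_0\cap(X\times S)$, with both coordinates generic, at which $dx\neq0$. Take a closed irreducible $V\subs V_0$ of dimension $n$ which is smooth at $p$ and has $dx\neq0$ on $T_pV$. Let $Z$ be the union of $V\cap Z_0$ and the singular locus of $V$.
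\end{proof}

\begin{lemma}\label{straighten}
Let $(V,Z)$ be barren and straight in $I$, and suppose that the projection $x'\colon V'\to\Xc_{I^c}$ is non-constant. Then there is a barren pair $(V_1,Z_1)$, with $k(V_1)\ge k(V)$, which is straight in a strictly larger set.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{scaling} to $x'$ on the set of smooth points of $V'$ where it has maximal rank. Since $L\times M$ is a real hypersurface of $V$, it is not covered by countably many proper analytic subsets. So we can choose $(\ell,p)\in L\times M$ such that $p\notin Z'$, the $S$-coordinate of $p$ is generic, and $(\ell,x'(p))$ is not in the Zariski closure of any proper special subvariety. Take the arcs $p(s)$ and $\phi(s)$ of the proposition through $p$. The same conditions hold at $(\ell,p(s))$ for all but countably many $s$. Fix such an $s$ in the interval given by Lemma~\ref{limit}, and put $\xi=\phi(s)o$.

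Let $V''\subs\Xc_{(I\cup J)^c}\times S$ be the component through $p(s)$ of the fibre of $V'$ over $\xi$. Let $Z''$ consist of the points of $V''$ which lie in $Z'$ or at which $x_J$ is not a submersion to $D$. Choose $x\in X$ with $I$-coordinates $\ell$, with $J$-coordinates in $\Delta$, and with its other coordinates equal to those of $p(s)$. Then $\phi(s)a_tx\to(\ell,x'(p(s)))$, so Lemma~\ref{limit} gives $\gamma_i\phi(s_i)a_{t_i}\to g$ with $gx$ generic. Put
\[V_1=g(\Lc\times\check\Delta\times V''),\]
and let $Z_1$ be the union of $g(\Lc\times\check\Delta\times Z'')$ with the part of $V_1$ lying over $S_{V_1}$. Then $\dim V_1=n$, and $k(V_1)\ge k(V)$ because $x'$ has maximal rank at $p(s)$. The point of $V_1$ given by $gx$ and the $S$-coordinate of $p(s)$ satisfies (2) and is not in $Z_1$. The pair has the product form required for straightness in $I\cup J$.

It remains to check (3). Near any point of $V''\minus Z''$, the implicit function theorem gives a holomorphic map $\tau(\eta,u)$ into $V'\minus Z'$, defined for $\eta\in D$ near $\xi$ and $u\in V''$ near that point, with $x_J(\tau(\eta,u))=\eta$ and $\tau(\xi,u)=(\xi,u)$. The maps
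\[\psi_i(\ell',w,v,u)=\gamma_i\Big(\ell',\ \tau\big(\eta_{s_i}(e^{-2t_i}w,e^{-t_i}v),u\big)\Big)\]
take values in $\gamma_i(V\minus Z)$, so they avoid $E$. By Proposition~\ref{scaling}(iii) they converge locally uniformly to $g(\ell',\delta(w,v),u)$. By Lemma~\ref{persist}, $V_1\minus Z_1$ avoids $E$.
\end{proof}

Now suppose that $x'$ is constant, so that the barren pair has the form
\begin{equation*}
\tag{$*$} V=\Lc\times\{c\}\times W,\qquad Z=\Lc\times\{c\}\times Z_W,
\end{equation*}
with $c\in X_{I^c}$ and $W\subs S$ of codimension $k=\dim L$. We enlarge $Z_W$ to contain $W\cap S_V$. Each diagonal ball in $L$ is homogeneous under a diagonally acting $\SU(d,1)$. Let $U\subs G_I$ be the product of the images of these groups, and let $H$ be as in Theorem~\ref{Ratner}. Each $h\in H$ is a limit of elements $\gamma_iu_i$ of $\Gamma U$, and $U$ preserves $V\minus Z$. So Lemma~\ref{persist} gives
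\begin{equation*}
\tag{$\dagger$} q\big(h(L\times\{c\})\big)\cap W\subs Z_W\quad\text{for all }h\in H.
\end{equation*}

\begin{lemma}\label{circle}
In the situation $(*)$, some circle subgroup of $H$ fixes $L$ pointwise and moves $c$.
\end{lemma}

\begin{proof}
For $i\in I$, the group $U$ fixes no boundary point of $X_i$. So $\bH$ lies in no proper rational parabolic subgroup, and is reductive by the Borel--Tits theorem. By minimality it is semisimple. Write $H=H_aH_b$, where $H_a$ is the product of the real simple factors to which $U$ projects non-trivially, and $H_b$ is the product of the others. The group $H_b$ centralizes $U$, so it fixes $L$ pointwise. It is generated by circles, so it suffices to show that $H_b$ moves $c$.

Suppose it does not, and let $x\in L\times\{c\}$ be generic. Then $Hx=H_ax$. The simple factors of $H_a$ are non-compact, so they act on disjoint sets of balls. Let $H'$ be one of them, and let $U'$ be a simple factor of $U$ which projects non-trivially to it. If $H'$ acts non-trivially on $X_i$, then $U'$ acts on $X_i$ through $H'$, so $i$ belongs to the block of $U'$. The totally geodesic orbit $Y_i$ of $H'$ in $X_i$ contains that of $U'$, which is the projection $L_i$ of $L$. Since it contains a complex geodesic, $Y_i$ is a complex subspace.

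For two such indices $i$ and $i'$, the unique $H'$-equivariant bijection $Y_i\to Y_{i'}$ is holomorphic or antiholomorphic. It restricts to the unique $U'$-equivariant bijection $L_i\to L_{i'}$, which is the one defined by $L$. So it is holomorphic and takes $x_i$ to $x_{i'}$. Thus the orbit of $x$ under $H'$ is a diagonal ball in these coordinates.

It follows that $Hx$ is a totally geodesic complex submanifold of positive dimension. The map $\Gamma_H\backslash H\to\Gamma\backslash G$ is proper, so $q(Hx)$ is a closed analytic subset of $S$. As $\bar S\minus S$ is finite, it is algebraic by the theorems of Remmert--Stein and Chow. So $Hx$ is weakly special and contains a generic point, whence $Hx=X$. This contradicts $(\dagger)$.
\end{proof}

The circle extends to an algebraic action of $\C^\times$ on $\Xc_{I^c}$. Let $c(\zeta)$ be the orbit of $c$, and let $\Sigma=\{\zeta\in\C^\times : c(\zeta)\in X_{I^c}\}$. In suitable ball coordinates the action on each factor is diagonal, so $|c_i(\zeta)|^2$ is a convex function of $\log|\zeta|$. Hence $\Sigma$ is a connected open annulus containing the unit circle.

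\begin{lemma}\label{annulus}
For every $\zeta\in\Sigma$ we have $q(L\times\{c(\zeta)\})\cap W\subs Z_W$.
\end{lemma}

\begin{proof}
Suppose that $q(\ell_0,c(\zeta_0))\in W\minus Z_W$. By $(\dagger)$ we have $|\zeta_0|\neq1$, and by symmetry we may assume $|\zeta_0|>1$. For $h\in\Gamma_H\backslash H$ define
\[\Phi_h\colon L\times\Sigma\to S\times\Sigma,\qquad\Phi_h(\ell,\zeta)=\big(q(h(\ell,c(\zeta))),\,\zeta\big).\]
The set $\Phi_h^{-1}((W\minus Z_W)\times\Sigma)$ is locally defined by $k$ equations in $k+1$ variables. Its fibres over $\Sigma$ are discrete by Lemma~\ref{persist}, because $\Lc\times\{c(\zeta)\}\times W$ is a $G$-translate of $V$. Its closure is therefore an analytic curve, with $\zeta$ non-constant on each irreducible component. Each component meets the preimage of $Z_W$ in a discrete set. If a component met $|\zeta|=1$, it would do so in uncountably many points, contrary to $(\dagger)$. Let $A_h$ be the union of the components which lie in $|\zeta|>1$. It is a closed analytic subset of $L\times\Sigma$, and $A_{hu}=u^{-1}A_h$ for $u\in U$.

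We average these curves in the manner of Ruelle and Sullivan \cite{RS}. Take a smooth compactly supported $\beta\ge0$ on $L$ with $\beta(\ell_0)>0$. As $U$ is unimodular and acts transitively with compact stabilizers, we can normalize its Haar measure so that
\[\int_U\beta(u\ell)\,du=\int_U\beta(u^{-1}\ell)\,du=1\quad\text{for all }\ell\in L.\]
For a compactly supported $2$-form $\alpha$ on $S\times\Sigma$, put
\[T(\alpha)=\int_{\Gamma_H\backslash H}\int_{A_h}\beta(\ell)\,\Phi_h^*\alpha\ dh.\]
By properness of $\Gamma_H\backslash H\to\Gamma\backslash G$, only a compact set of triples $(h,\ell,\zeta)$ contributes. Apart from discrete subsets, the curves $A_h$ form a subanalytic family there, so their areas are uniformly bounded. Thus $T$ is a positive current of bidimension $(1,1)$, and it vanishes on $|\zeta|<1$. The point $(\ell_0,\zeta_0)$ of $A_1$ persists for $h$ near $1$, by Lemma~\ref{persist}. So the positive measure $T\wedge i\,d\zeta\wedge d\bar\zeta$ is not zero.

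Next we show that $T$ is closed. Let $\theta$ be a compactly supported $1$-form. We apply Stokes' theorem on $A_h$, insert the normalizing integral, and then substitute $\ell=u\ell'$ and $h'=hu$. This gives
\begin{align*}
-T(d\theta)&=\int_U\int_{\Gamma_H\backslash H}\int_{A_h}\beta(u^{-1}\ell)\,d\beta\wedge\Phi_h^*\theta\ dh\,du\\
&=\int_{\Gamma_H\backslash H}\int_{A_{h'}}\beta(\ell')\ d\Big(\int_U\beta(u\ell')\,du\Big)\wedge\Phi_{h'}^*\theta\ dh'=0.
\end{align*}

Let $Q=\bar S\minus S$, and regard $T$ as a closed positive current on $(\PP^N\minus Q)\times\Sigma$. For each of the finitely many $y\in Q$, the curve $\{y\}\times\Sigma$ is irreducible and meets the region $|\zeta|<1$, where $T$ extends by zero. By Theorem~\ref{Siu}, $T$ extends to a closed positive current on $\PP^N\times\Sigma$ which still vanishes in that region. Its direct image on $\Sigma$ is a closed current of degree zero, and so is a constant. The constant is zero, as we see on $|\zeta|<1$. This contradicts $T\wedge i\,d\zeta\wedge d\bar\zeta\neq0$.
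\end{proof}

\begin{prop}\label{none}
There is no barren pair.
\end{prop}

\begin{proof}
Otherwise, choose one with $k(V)$ maximal and, subject to that, straight in as large a set $I$ as possible. By Lemma~\ref{straighten} it has the form $(*)$. Let $C$ be the Zariski closure of the curve $c(\C^\times)$ supplied by Lemma~\ref{circle}. Since $I^c$ is non-empty we have $k<n$, so $\dim W\ge1$. By (2) and the Baire category theorem, $W\minus Z_W$ contains a generic point. Let $W'$ be a closed irreducible hypersurface of $W$ through such a point, and put
\[V^+=\Lc\times C\times W'.\]
This variety has dimension $n$ and satisfies (1) and (2). Let $Z^+$ consist of its singular points, its points over $Z_W$, and its points over the finite set $C\minus c(\C^\times)$. By Lemma~\ref{annulus}, the pair $(V^+,Z^+)$ is barren. But $k(V^+)=k(V)+1$, a contradiction.
\end{proof}

Theorem~\ref{main} now follows from Lemma~\ref{start} and Proposition~\ref{none}.

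\end{document}
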